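# Robust Equilibria of Supermodular Games and the Limits of Potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize robustness to incomplete information in finite supermodular games with any number of players and actions. A profile is strictly robust if and only if two explicit finite systems of linear inequalities have no solution. In generic games the same condition characterizes robustness in the sense of Kajii and Morris. We use this to settle whether robust equilibria must maximize a monotone potential, a converse previously established for two actions. Generically they must when players have at most three actions, or have concave payoffs. With four actions they need not: on an open set of games there is a robust equilibrium that no monotone or generalized potential selects.

## 1 Introduction

An equilibrium of a complete information game can be destroyed by a small probability that payoffs are different, because doubt spreads through higher-order beliefs (Rubinstein, 1989; Carlsson and van Damme, 1993). Kajii and Morris (1997) called an equilibrium *robust* if it survives every such perturbation, and asked which equilibria are robust. The most general of the standard sufficient conditions are the monotone and generalized potentials of Morris and Ui (2005). Oyama and Takahashi (2020) proved that a monotone potential is also necessary in generic supermodular games with two actions. To our knowledge, two questions have remained open for supermodular games with more actions. Which equilibria are robust? And do potentials find all of them?

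We answer both. Starting from an action profile, let the players raise their actions one at a time, in a random order, with each player possibly moving several times. Tell each player the entire list of actions that he will pass through, and nothing else. The random order is *obedient* if he is then willing to make each of his moves, given the moves that he expects to have preceded it. We show that a profile is strictly robust exactly when no obedient random order leads away from it, either upward or downward.

Why is the problem harder with more actions? To turn a random order into contagion, one gives each type a date at which it switches, and argues by induction on dates. With two actions a type has a single date, and a large common shift hides its place in the order. With more actions a type has several dates. The gaps between them reveal what the others have done in the meantime, and this can destroy obedience.

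Our way around this has a parallel in Rospuskova, Tamuz and Zhang (2026), who study agents that observe overlapping windows of independent signals. Their analysis turns on the *information boundary*, the signals that lie in one window and not in the next. Sums over large boundaries are predictable, and this lets coordination sustain itself. When boundaries consist of a single signal they form a *bottleneck*, along which doubt passes from each observation to the next.

Our construction can be described in these terms. We place signals on a line and let the date of the $n$th move be the sum of the first $n$ signals. Between two moves of the same player lies an information boundary, with one signal for each intervening step. If the signals were identically distributed, the sum over the boundary would tell him roughly how many moves he had missed. We instead give the signals such different scales that the sum over any boundary is statistically indistinguishable from a single signal. Contagion can then follow any obedient order. When there is no obedient order, we construct self-sustaining bounds on play, which confine an equilibrium near the given profile.

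The characterization also shows what potentials miss. A type knows in advance every move that it will make, and a potential cannot use this knowledge. This makes no difference with three actions or with concave payoffs. We give a $4\times2\times2$ game in which it does.

### 1.1 Related literature

Sufficient conditions for robustness were given by Kajii and Morris (1997), Ui (2001) and Morris and Ui (2005). The closest results to ours are those of Oyama and Takahashi (2020) and of Morris, Oyama and Takahashi (2023). The latter introduce strict robustness. They show that a strict monotone potential implies it in supermodular games, and that the converse holds with two actions. With two actions, our obedience condition is a form of the sequential obedience of Morris, Oyama and Takahashi (2024). Our proof of sufficiency extends the counting argument in this line of work.

With three actions, Oyama and Takahashi (2011) show that an equilibrium selected by global games under every noise structure can fail to be robust. Global games therefore do not suffice to test robustness. We use them only for Lemma 3, which is a version of the known fact that the global game selection is contagious from both sides (Frankel, Morris and Pauzner, 2003; Basteck, Daniëls and Heinemann, 2013). Gossner and Veiel describe by linear constraints the distributions of rationalizable actions that common priors can generate in finite games. Their work is close in spirit to our Proposition 2.

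Our arguments resemble those of Rospuskova, Tamuz and Zhang (2026): self-sustaining families with slack on one side, and contagion across one-signal boundaries on the other. We do not need their concentration estimates. Self-sustaining events go back to Monderer and Samet (1989). The statement about random dates that we need, Lemma 2, is due to Jakobsen, Sørensen and Conitzer (2016), who used it to time extensive-form games. We include a proof.

## 2 Model

There is a finite set $I$ of players. Player $i$ has actions $A_i=\{0,1,\dots,m_i\}$ and a payoff function $g_i\colon A\to\mathbb R$, where $A=\prod_iA_i$. The game $g$ is *supermodular*: for $k>b$, the difference $g_i(k,a_{-i})-g_i(b,a_{-i})$ is nondecreasing in $a_{-i}$.

We write $\mathbf 0$ and $\mathbf m$ for the lowest and highest profiles, $M=\sum_im_i$, and $\|g\|=\max_{i,a}|g_i(a)|$. For $\theta\in\mathbb R$, let $g^\theta$ be the supermodular game with payoffs
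$$g_i^\theta(a)=g_i(a)+\theta a_i .$$

An *elaboration* consists of countable type sets $T_i$, a common prior $P$ on $T=\prod_iT_i$ under which every type has positive probability, and bounded payoffs $u_i\colon A\times T\to\mathbb R$. Given $\eta\ge0$, a type $t_i$ is *normal* if
$$\sum_{t_{-i}}P(t_{-i}\mid t_i)\max_a|u_i(a,t)-g_i(a)|\le\eta .$$
An *$(\varepsilon,\eta)$-elaboration* of $g$ is one in which all types are normal with probability at least $1-\varepsilon$. By an equilibrium we mean a Bayes–Nash equilibrium in behavior strategies.

**Definition 1.** A profile $a^*$ is *robust* if for every $\delta>0$ there is an $\varepsilon>0$ such that every $(\varepsilon,0)$-elaboration has an equilibrium in which $a^*$ is played with probability at least $1-\delta$. It is *strictly robust* if for every $\delta>0$ there are $\varepsilon,\eta>0$ such that the same holds for every $(\varepsilon,\eta)$-elaboration.

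### 2.1 Ascents and Obedience

An *ascent* from a profile $a$ is a finite sequence of profiles that starts at $a$, and in which each step raises the action of exactly one player, by any amount. We call the steps *moves*. An ascent is *nontrivial* if it has at least one move. It has at most $M$ moves, so there are finitely many ascents.

Player $i$'s *itinerary* in an ascent $\gamma$ is the list $c_i(\gamma)=(k_0<k_1<\dots<k_l)$ of actions that he takes. We denote by $a_{-i}(\gamma,s)$ the profile of his opponents at the time of his $s$th move.

**Definition 2.** A distribution $\mu$ on the ascents from $a$ is *obedient* if
$$\sum_{\gamma:\,c_i(\gamma)=c}\mu(\gamma)\Big[g_i\big(k_s,a_{-i}(\gamma,s)\big)-g_i\big(b,a_{-i}(\gamma,s)\big)\Big]\ge0\tag{1}$$
for every player $i$, every itinerary $c=(k_0,\dots,k_l)$, every $1\le s\le l$, and every $b$ with $k_{s-1}\le b<k_s$. It is *strictly obedient* if the inequality is strict whenever $c$ has positive probability.

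A distribution that is obedient in $g$ is strictly obedient in $g^\theta$ for every $\theta>0$.

Reversing the order of every action set preserves supermodularity. We define *descents*, and obedience for descents, by this reversal. Every statement about ascents thus has a mirror image for descents, with $\theta$ replaced by $-\theta$.

**Definition 3.** A profile $a^*$ is *contagion-proof* if there is no obedient distribution on the nontrivial ascents from $a^*$, and none on the nontrivial descents from $a^*$.

This can be checked by solving two finite linear programs. For example, in a symmetric $2\times2$ coordination game, $\mathbf 0$ is contagion-proof exactly when it is strictly risk dominant. Otherwise the distribution in which both players move, each going first with probability one half, is obedient.

Our main theorem is the following.

**Theorem 1.** *Let $g$ be a finite supermodular game.*

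1. *A profile is strictly robust in $g$ if and only if it is contagion-proof.*
2. *For all but finitely many $\theta$, a profile is robust in $g^\theta$ if and only if it is contagion-proof in $g^\theta$.*

The second part is the sense in which the characterization of robustness is generic. The next two sections explain the two directions of the theorem. All proofs are in the appendix.

## 3 Robustness from Self-Sustaining Bounds

Fix an elaboration and $\theta>0$. A pure strategy profile $\overline\sigma$ is a *self-sustaining ceiling with slack $\theta$* if it satisfies two conditions:

- Every abnormal type of player $i$ plays $m_i$.
- Every normal type $t_i$, when given the payoffs $g_i^\theta$, has a best response to $\overline\sigma_{-i}$ that is at most $\overline\sigma_i(t_i)$.

A *self-sustaining floor* is the mirror image.

**Lemma 1.** *Suppose that $\theta>2\eta$, and that $\underline\sigma\le\overline\sigma$ are a self-sustaining floor and ceiling with slack $\theta$. Then the elaboration has an equilibrium in which each type $t_i$ plays only actions between $\underline\sigma_i(t_i)$ and $\overline\sigma_i(t_i)$.*

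To find a ceiling, we start the normal types at $a^*$ and let them raise their actions in turns. At every state this traces an ascent. The law of that ascent is obedient, up to errors caused by the abnormal types and by the slack. If $a^*$ is contagion-proof, these errors can support only a small mass of nontrivial ascents.

**Proposition 1.** *If $a^*$ is contagion-proof, then there are $C,\eta>0$ such that, for every $\varepsilon>0$, every $(\varepsilon,\eta)$-elaboration has an equilibrium in which $a^*$ is played with probability at least $1-C\varepsilon$.*

## 4 Contagion through Bottlenecks

The converse requires dates for the moves of an ascent that tell a player almost nothing about where his moves fall in the order. For a random vector $X$ and an index set $S$, write $X_S$ for the corresponding subvector. Write $d_{TV}$ for total variation distance.

**Lemma 2** (Jakobsen, Sørensen and Conitzer). *For every $N$ and $\delta>0$ there is a finitely supported random vector of positive integers $X_1<\dots<X_N$ such that $d_{TV}(X_S,X_{S'})\le\delta$ whenever $S,S'\subseteq\{1,\dots,N\}$ have the same size.*

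We let a type consist of an itinerary together with the dates of its moves. A few types learn too much from their dates, and we make the highest action dominant for them. These types are the seeds of the contagion. Every other type holds nearly the beliefs that appear in (1).

**Proposition 2.** *Let $\mu$ be a strictly obedient distribution on the ascents from $\mathbf 0$. For every $\varepsilon>0$ there is a finite $(\varepsilon,0)$-elaboration, whose types are generated together with an ascent $\gamma\sim\mu$, such that in every equilibrium the profile played is almost surely at least the endpoint of $\gamma$.*

This contagion starts at $\mathbf 0$, while Definition 3 concerns ascents from $a^*$. The next lemma connects the two.

**Lemma 3.** *There are a profile $a^\circ$, an obedient distribution on ascents from $\mathbf 0$ that end at $a^\circ$, and an obedient distribution on descents from $\mathbf m$ that end at $a^\circ$.*

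A strictly robust profile must equal $a^\circ$. Any obedient way of leaving it upward can then be appended to the ascent from $\mathbf 0$, and Proposition 2 applies.

## 5 When Potentials Suffice

For a function $f$ on $A$, a belief $\pi$ on $A_{-i}$ and a set $B\subseteq A_i$, let $br_f(\pi\mid B)$ be the set of maximizers of $f(\cdot,\pi)$ in $B$. Let $A_i^+=\{a_i^*,\dots,m_i\}$ and $A_i^-=\{0,\dots,a_i^*\}$.

The profile $a^*$ is a *strict monotone potential maximizer* (Oyama, Takahashi and Hofbauer, 2008) if it is the unique maximizer of some $v\colon A\to\mathbb R$ such that, for all $i$ and $\pi$,
$$\max br_v(\pi\mid A_i^+)\ge\max br_{g_i}(\pi\mid A_i^+),\qquad \min br_v(\pi\mid A_i^-)\le\min br_{g_i}(\pi\mid A_i^-).\tag{2}$$
The weaker notion of a *monotone potential maximizer* (Morris and Ui, 2005) exchanges $\max$ and $\min$ on the two right-hand sides.

We say that player $i$ has *concave payoffs* if $g_i(k+1,a_{-i})-g_i(k,a_{-i})$ is nonincreasing in $k$ for every $a_{-i}$.

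**Theorem 2.** *Suppose that each player has at most three actions or has concave payoffs. Then every strictly robust profile is a strict monotone potential maximizer.*

Together with the sufficiency result of Morris, Oyama and Takahashi (2023), this makes the two properties equivalent in such games. By Theorem 1, they are generically equivalent to robustness.

Morris and Ui also define a broader notion. Each player has a collection $\mathcal A_i$ of nonempty sets that cover $A_i$, and $F$ is a function on $\prod_i\mathcal A_i$. Let $Q$ be a belief about the opponents' sets, and let $\pi$ be a belief about their actions obtained by selecting actions from those sets. The function $F$ is a *generalized potential* if, for all such $i$, $Q$ and $\pi$, every inclusion-maximal maximizer of $F(\cdot,Q)$ contains a best response to $\pi$. A *generalized potential maximizer* is a product set that uniquely maximizes such an $F$. The resulting prediction is the set of correlated equilibria supported on that product set.

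**Theorem 3.** *There is a nonempty open set of supermodular $4\times2\times2$ games in which:*

1. *$\mathbf 0$ is strictly robust;*
2. *$\mathbf 0$ is not a monotone potential maximizer;*
3. *every generalized potential maximizer contains the strict equilibrium $(3,1,1)$.*

These games are perturbations of the following one. Players $X,Y,Z$ choose $x\in\{0,1,2,3\}$ and $y,z\in\{0,1\}$. Action $0$ pays zero to each player. The other payoffs are:

| | $x=0$ | $x=1$ | $x=2$ | $x=3$ |
|---|---|---|---|---|
| payoff of $X$ | $0$ | $2y+2z-1$ | $2y+4z-2$ | $4y+5z-3$ |
| payoff of $Y$ from $y=1$ | $-1$ | $-1$ | $-1$ | $1$ |
| payoff of $Z$ from $z=1$ | $-4$ | $-3$ | $1$ | $1$ |

The successive increments of $X$'s payoff are $2y+2z-1$, $2z-1$ and $2y+z-1$, so the game is supermodular. Consider the following random ascent from $\mathbf 0$:

$$\begin{array}{ll}
\text{probability }1/2:& Y,\quad X\to1,\quad X\to3,\quad Z;\\
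\text{probability }1/4:& X\to1,\quad Z,\quad X\to2,\quad X\to3,\quad Y;\\
\text{probability }1/4:& X\to1,\quad X\to2,\quad Z,\quad X\to3,\quad Y.
\end{array}\tag{3}$$

If each player is told of his moves only as they come, then every move is a best response. After a small perturbation, this rules out a potential. A type of $X$, however, knows from the start whether it will stop at $2$. If it will, then it knows that nobody precedes its first move, and it refuses to make that move. We show that no other distribution is obedient either.

## 6 Conclusion

In finite supermodular games, strict robustness is decided by finitely many linear inequalities, and so is robustness in generic games. Potentials give the complete answer with up to three actions or with concave payoffs, and not in general.

We have not characterized robustness in the exceptional games of Theorem 1, where it may differ from strict robustness. Our arguments also rely on supermodularity in both directions, and the problem for general finite games remains open.

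## A Proofs

### A.1 Proof of Lemma 1

Restrict each type $t_i$ to the actions between $\underline\sigma_i(t_i)$ and $\overline\sigma_i(t_i)$. This places no restriction on abnormal types. The restricted game has an equilibrium $\sigma$ by the Kakutani–Fan–Glicksberg theorem, since types are countable, actions are finite and payoffs are bounded.

Let $t_i$ be normal, and let $k>\overline\sigma_i(t_i)$. Let $b\le\overline\sigma_i(t_i)$ be a best response to $\overline\sigma_{-i}$ under $g_i^\theta$. Under $g_i$, action $b$ beats $k$ against $\overline\sigma_{-i}$ by at least $\theta(k-b)\ge\theta$. By supermodularity, it beats $k$ by at least as much against $\sigma_{-i}$. Under $u_i$ it therefore beats $k$ by at least $\theta-2\eta>0$.

So no action above the ceiling is a best response to $\sigma_{-i}$, and likewise no action below the floor. Hence $\sigma$ is an equilibrium of the unrestricted game. ∎

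### A.2 Proof of Proposition 1

By compactness there is a $\kappa>0$ with the following property. For every nonzero nonnegative measure $\mu$ on the nontrivial ascents from $a^*$, with total mass $|\mu|$, some left-hand side of (1) is at most $-\kappa|\mu|$. Choose $\kappa$ so that this also holds for descents. Let $\theta=\kappa/(2M)$ and $\eta=\theta/3$, and fix an $(\varepsilon,\eta)$-elaboration.

Start with the profile in which normal types of player $i$ play $a_i^*$ and abnormal types play $m_i$. Let the players take turns cyclically. On $i$'s turn, each normal type of $i$ computes its largest best response under $g_i^\theta$ to the current profile. It moves to that action if the action is higher than its current one.

Each type moves finitely often, so the profiles increase to a limit $\overline\sigma$. At each of its turns, a normal type has a best response that is at most $\overline\sigma_i(t_i)$. By dominated convergence the same is true in the limit. Thus $\overline\sigma$ is a self-sustaining ceiling with slack $\theta$.

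At a state $t$ at which all types are normal, the process traces an ascent $\gamma(t)$ from $a^*$. Player $i$'s itinerary depends only on $t_i$. For a nontrivial ascent $\gamma$, let
$$\mu(\gamma)=P\big(\text{all types are normal and }\gamma(t)=\gamma\big).$$

Fix $i,c,s,b$ as in (1). Consider a normal type $t_i$ with itinerary $c$, and let $\sigma$ be the profile at the time of its $s$th move. Since $k_s$ is then a best response under $g_i^\theta$,
$$\sum_{t_{-i}}P(t)\Big[g_i\big(k_s,\sigma_{-i}(t_{-i})\big)-g_i\big(b,\sigma_{-i}(t_{-i})\big)+\theta M\Big]\ge0 .$$

Sum this over all such types. The states at which some type is abnormal contribute at most $(2\|g\|+\theta M)\varepsilon$. At every other state, $\sigma_{-i}(t_{-i})=a_{-i}(\gamma(t),s)$. Since $\theta M=\kappa/2$, every left-hand side of (1) is therefore at least
$$-\frac\kappa2|\mu|-\Big(2\|g\|+\frac\kappa2\Big)\varepsilon .$$
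By the choice of $\kappa$, it follows that $|\mu|\le(1+4\|g\|/\kappa)\varepsilon$.

The mirror argument gives a floor $\underline\sigma\le a^*\le\overline\sigma$ with the same bound. So the floor and the ceiling both equal $a^*$ with probability at least $1-(3+8\|g\|/\kappa)\varepsilon$. Lemma 1 completes the proof. ∎

### A.3 Proof of Lemma 2

We show by induction on $l$ that, for every $\delta$, the conclusion can be achieved for all index sets of size at most $l$. For $l=0$, take $X_n=n$.

Let $Y_1<\dots<Y_N$ achieve it for $l-1$ and $\delta/3$. Fix an integer $R$ larger than every possible value of $Y_N$, and an integer $B\ge3N^2/\delta$. Given $Y$, draw independent signals:

- $W_1$ is uniform on $\{1,\dots,B^R\}$;
- $W_n$ is uniform on $\{1,\dots,B^{Y_n}\}$, for $2\le n\le N$.

Let $X_n=W_1+\dots+W_n$.

Take $S=\{n_1<\dots<n_j\}$ with $1\le j\le l$. Observing $X_S$ is equivalent to observing the sums of the signals over the blocks $[1,n_1],(n_1,n_2],\dots,(n_{j-1},n_j]$. Given $Y$, these sums are independent.

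Each block has one signal whose range is at least $B$ times the range of every other signal in the block. It is $W_1$ in the first block, and the last signal in each other block. Shifting a uniform variable on $\{1,\dots,L\}$ by an integer $h\ge0$ changes its law by at most $h/L$ in total variation. So, given $Y$, each block sum is within $N/B$ of this one signal.

The vector of block sums is therefore within $N^2/B\le\delta/3$ of $(W_1,W_{n_2},\dots,W_{n_j})$. The law of the latter vector is obtained from the law of $(Y_{n_2},\dots,Y_{n_j})$ by a Markov kernel that does not depend on $S$. By the induction hypothesis, two index sets of size $j$ give laws of this vector that are within $\delta/3$ of each other. The triangle inequality completes the induction. ∎

### A.4 Proof of Proposition 2

Take $X_1<\dots<X_M$ from Lemma 2, with a parameter $\delta$ to be chosen. Draw $\gamma\sim\mu$ independently of $X$, and give the $n$th move of $\gamma$ the date $X_n$. Player $i$'s type consists of $c_i(\gamma)$ and the dates of his own moves.

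Condition on $c_i(\gamma)=c$. All ascents with this itinerary give $i$ the same number of moves. So the law of his dates given $\gamma$ is within $\delta$ of their unconditional law. The joint law of $\gamma$ and the dates is then within $\delta$ of the product of its marginals. Equivalently,
$$\mathbb E\Big[d_{TV}\big(P(\gamma\in\cdot\mid t_i),\,\mu(\cdot\mid c)\big)\,\Big|\,c_i(\gamma)=c\Big]\le\delta .$$

Call a type a *seed* if this distance exceeds $\sqrt\delta$. By Markov's inequality, some player is a seed with probability at most $|I|\sqrt\delta$. Give seeds the payoff $u_i(a,t)=a_i$, and give all other types the payoff $g_i$.

Choose $\delta$ so that $|I|\sqrt\delta\le\varepsilon$, and so that $4\|g\|\sqrt\delta$ is smaller than every left-hand side of (1) for an itinerary of positive probability. We then have a finite $(\varepsilon,0)$-elaboration. Moreover, each non-seed type strictly satisfies the obedience inequalities for its itinerary under its own posterior.

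Fix an equilibrium. We show by induction on the date that a type whose $s$th move is to $k_s$ plays only actions that are at least $k_s$.

Seeds play $m_i$, so consider a non-seed. At every state that this type considers possible, all earlier moves of $\gamma$ have smaller dates. By the induction hypothesis, and since $\gamma$ starts at $\mathbf 0$, the opponents play at least $a_{-i}(\gamma,s)$, and the type itself plays at least $k_{s-1}$. By supermodularity and its strict obedience inequalities, $k_s$ is strictly better for it than every $b$ with $k_{s-1}\le b<k_s$. So it plays at least $k_s$.

Applying this to the last move of each player proves the proposition. ∎

### A.5 Proof of Lemma 3

Fix $\nu>0$ and $R>2\|g\|/\nu$. Let $(\xi_i)$ be independent and uniform on $[0,1]$. Consider profiles of nondecreasing right-continuous functions $\sigma_i\colon\mathbb R\to A_i$ that equal $0$ below $-R$ and $m_i$ from $R$ on. These profiles form a complete lattice. Define
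$$U_i(k,y)=\mathbb E\,g_i\Big(k,\big(\sigma_j(y+\xi_j-\xi_i)\big)_{j\ne i}\Big)+\nu ky .$$

This is continuous in $y$. By supermodularity, its largest maximizer in $k$ is nondecreasing in $y$ and in $\sigma_{-i}$. That maximizer is also upper semicontinuous in $y$, and hence right-continuous, and it has the required values outside $[-R,R)$. By Tarski's theorem there is a profile $\sigma$ in which each $\sigma_i(y)$ is the largest maximizer. By continuity, if $\sigma_i$ jumps from $k$ to $k'$ at $y$, then both $k$ and $k'$ maximize $U_i(\cdot,y)$.

As $x$ increases, the profile $(\sigma_i(x+\xi_i))_i$ almost surely traces an ascent from $\mathbf 0$ to $\mathbf m$. The itineraries are deterministic. When $i$ makes the move associated with the jump point $y$, his opponents play $(\sigma_j(y+\xi_j-\xi_i))_{j\neq i}$. Writing $\mathbb E$ for the expectation over these actions, we have for every action $b$
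$$\mathbb E[g_i(k',\cdot)-g_i(b,\cdot)]\ge-\nu y(k'-b),\qquad \mathbb E[g_i(k,\cdot)-g_i(b,\cdot)]\ge\nu y(b-k).\tag{4}$$

There are at most $M$ jump points in all. So one of the intervals $[2n,2n+1]$, $0\le n\le M$, contains none. At $x=2n$ the ascent is therefore at a deterministic profile $a^\circ$.

The moves before $a^\circ$ have $y<2M$. By the first inequality in (4), they form a random ascent from $\mathbf 0$ to $a^\circ$ that violates (1) by at most $2\nu M^2$. The moves after $a^\circ$ have $y>0$. By the second inequality, when reversed they form an obedient random descent from $\mathbf m$ to $a^\circ$.

Let $\nu\to0$ along a sequence on which $a^\circ$ is constant and both distributions converge. The limits are obedient. ∎

### A.6 Proof of Theorem 1

By Proposition 1, a contagion-proof profile is strictly robust, and hence robust. For the converse, consider the following property of a profile $a^*$.

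**(P)** Every ascent in the support of an obedient distribution on ascents from $\mathbf 0$ ends at a profile that is at most $a^*$. Every descent in the support of an obedient distribution on descents from $\mathbf m$ ends at a profile that is at least $a^*$.

**Claim A.1.** *A profile that satisfies* (P) *is contagion-proof.*

*Proof.* By Lemma 3 and (P), $a^\circ\le a^*\le a^\circ$. So there is an obedient distribution $\mu'$ on ascents from $\mathbf 0$ to $a^*$.

Suppose that $\mu$ is an obedient distribution on nontrivial ascents from $a^*$. Draw ascents from $\mu'$ and $\mu$ independently, and concatenate them. Player $i$'s itinerary splits uniquely at $a_i^*$ into his itineraries in the two parts. By independence, conditioning on the whole itinerary conditions each part only on its own itinerary. So the concatenation is obedient. Its endpoint is not at most $a^*$, which contradicts (P). Descents are symmetric. ∎

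**Claim A.2.** *A strictly robust profile satisfies* (P).

*Proof.* Suppose that an obedient $\mu$ gives positive probability to an ascent $\gamma$ from $\mathbf 0$ whose endpoint is not at most $a^*$. For every $\theta>0$, the distribution $\mu$ is strictly obedient in $g^\theta$.

For every $\varepsilon>0$, Proposition 2 gives an $(\varepsilon,0)$-elaboration of $g^\theta$ in which every equilibrium plays $a^*$ with probability at most $1-\mu(\gamma)$. This is an $(\varepsilon,\theta M)$-elaboration of $g$. Since $\varepsilon$ and $\theta$ are arbitrary, $a^*$ is not strictly robust. Descents are symmetric. ∎

These two claims prove the first part of the theorem.

For the second part, let $\Gamma$ be a set of ascents from $\mathbf 0$. Let $\Theta_\Gamma$ be the set of $\theta$ for which $g^\theta$ has an obedient distribution with support $\Gamma$. If $\theta\in\Theta_\Gamma$ and $\theta>\inf\Theta_\Gamma$, then $g^\theta$ has a strictly obedient distribution with support $\Gamma$, namely one that is obedient at a smaller parameter.

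Exclude the finitely many values $\inf\Theta_\Gamma$, and the corresponding values for descents. For any other $\theta$, the proof of Claim A.2 applies to $g^\theta$ without perturbing its payoffs. So every robust profile of $g^\theta$ satisfies (P), and is contagion-proof by Claim A.1. ∎

### A.7 Proof of Theorem 2

Let $a^*$ be strictly robust, and hence contagion-proof. Call a move *allowed* if it raises the action of a player with concave payoffs by exactly one, or if it is any move of another player. An ascent is allowed if all of its moves are.

A distribution $\mu$ on allowed ascents from $a^*$ is *pooled obedient* if, for every $i$, every allowed move $k\to k'$ of $i$, and every $k\le b<k'$,
$$\sum_{\gamma\text{ in which }i\text{ moves }k\to k'}\mu(\gamma)\big[g_i(k',a_{-i})-g_i(b,a_{-i})\big]\ge0 .\tag{5}$$
Here $a_{-i}$ is the opponents' profile at the time of that move.

**Claim A.3.** *There is no pooled obedient distribution on the nontrivial allowed ascents from $a^*$.*

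*Proof.* Suppose that $\mu$ is one. Run independent copies $\gamma^1,\gamma^2,\dots$ of it, one after another. Let $\gamma^*$ record the highest action that each player has taken so far.

Then $\gamma^*$ is a nontrivial ascent from $a^*$. Almost surely, it takes each player to the highest action that he reaches on the support of $\mu$. Each move of $\gamma^*$ is triggered by a move in some copy. At that moment the opponents' actions in $\gamma^*$ are at least their actions in the copy. By supermodularity, it suffices to check (1) with the opponents' actions in the triggering copy.

A player with concave payoffs has a deterministic itinerary in $\gamma^*$. His move $k\to k+1$ is triggered by the first copy that contains this move. That copy has the law of $\mu$ conditioned on containing the move, so (5) gives (1).

Any other player has at most two actions above $a_i^*$. Label $a_i^*$ and the actions above it $0,1,2$. His first move in $\gamma^*$ is triggered by the first copy in which he moves, and it almost surely determines his whole itinerary in $\gamma^*$. Given that itinerary, the triggering copy thus has the law of $\mu$ conditioned on that first move. Again (5) gives (1).

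It remains to consider his move $1\to2$ in $\gamma^*$, for which $b=1$. Condition further on his itineraries in all the copies. The triggering copy then has the law of $\mu$ conditioned on the itinerary $(0,1,2)$, or conditioned on the itinerary $(0,2)$. These are the events that he moves $1\to2$ and that he moves $0\to2$. In either case (5) with $b=1$ applies.

So the law of $\gamma^*$ is obedient, which is a contradiction. ∎

By Claim A.3 and the minimax theorem, there are multipliers $\lambda_i(k,k',b)\ge0$ with the following property. If each allowed move is given the weight
$$w_i(k,k',a_{-i})=\sum_{k\le b<k'}\lambda_i(k,k',b)\big[g_i(k',a_{-i})-g_i(b,a_{-i})\big],$$
then every nontrivial allowed ascent from $a^*$ has negative total weight.

For $a\ge a^*$, let $v^+(a)$ be the largest total weight of an allowed ascent from $a^*$ to $a$. Then $v^+(a^*)=0$, and $v^+$ is negative elsewhere. Define $v^-$ symmetrically using descents, and let
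$$v(a)=v^+(a\vee a^*)+v^-(a\wedge a^*).$$
This function is uniquely maximized at $a^*$.

Let $k\to k'$ be an allowed move with $k\ge a_i^*$. Appending this move to an optimal ascent, and then using supermodularity, gives
$$v(k',a_{-i})-v(k,a_{-i})\ge w_i(k,k',a_{-i}\vee a^*_{-i})\ge w_i(k,k',a_{-i}).\tag{6}$$

Fix a belief $\pi$, and let $k^*=\max br_{g_i}(\pi\mid A_i^+)$. We claim that $v(k^*,\pi)\ge v(k,\pi)$ for all $a_i^*\le k<k^*$.

- If all of $i$'s moves are allowed, this follows from (6), because $w_i(k,k^*,\cdot)$ has nonnegative expectation under $\pi$.
- If $i$ has concave payoffs, then $g_i(\cdot,\pi)$ is nondecreasing between $a_i^*$ and $k^*$. Applying (6) to unit moves shows that $v(\cdot,\pi)$ is too.

Hence $\max br_v(\pi\mid A_i^+)\ge k^*$. This is the first inequality in (2), and the second is symmetric. ∎

### A.8 Proof of Theorem 3

Let $g$ be the game in the table of Section 5.

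**Claim A.4.** *The profile $\mathbf 0$ is contagion-proof in $g$.*

*Proof.* There are no nontrivial descents from $\mathbf 0$. Suppose that $\mu$ is an obedient distribution on nontrivial ascents.

Let $G_Y$ be the payoff of $Y$ at the moment he moves, with $G_Y=0$ if he never does. Define $G_Z$ in the same way. Obedience gives $\mathbb E[4G_Y+3G_Z]\ge0$. We reach a contradiction by showing that
$$V=\mathbb E[4G_Y+3G_Z\mid c_X=c]$$
is negative for every itinerary $c$ of positive probability.

Given $c$, let $p_k$ and $q_k$ be the probabilities that $Y$ and $Z$, respectively, move before $X$ first takes an action that is at least $k$. Both are nondecreasing in $k$.

If $c$ ends at $3$, then the conditional means of $G_Y$ and $G_Z$ are at most $1-2p_3$ and $1-q_1-4q_2$. So
$$V\le7-8p_3-3q_1-12q_2 .$$
There are three cases.

- If $c=(0,3)$ or $c=(0,1,3)$, then $q_2=q_3$. Comparing actions $3$ and $1$ gives $2p_3+3q_2\ge2$. So $V\le-1$.
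- If $c=(0,2,3)$, then $q_1=q_2$. Comparing $2$ and $1$ gives $q_2\ge1/2$. So $V\le-1/2$.
- If $c=(0,1,2,3)$, the first two moves give $p_1+q_1\ge1/2$ and $q_2\ge1/2$. Then $8p_3+3q_1\ge3/2$, so $V\le-1/2$.

If $c$ ends at $2$, then $G_Y\le0$, and comparing $2$ and $1$ gives $q_2\ge1/2$. So $V\le3(1-4q_2)<0$.

If $c$ ends at $0$ or $1$, then every move of $Y$ or $Z$ has a negative payoff. One of them moves with positive conditional probability. For $c=(0)$ this is because the ascent is nontrivial, and for $c=(0,1)$ it is because $p_1+q_1\ge1/2$. So again $V<0$. ∎

Being contagion-proof is an open condition on the payoffs, by compactness. By Theorem 1, $\mathbf 0$ is therefore strictly robust in every supermodular game close to $g$.

We now turn to potentials. Group the moves in (3) into six *agents*. Each agent has a target action, and a belief about the opponents' actions at the time of its move.

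| Agent | Target | Belief | Expected payoffs in $g$, by action |
|---|---|---|---|
| $X:0\to1$ | $1$ | $\mathbb E(y,z)=(\frac12,0)$ | $0,\ 0,\ -1,\ -1$ |
| $X:1\to2$ | $2$ | $\mathbb E(y,z)=(0,\frac12)$ | $0,\ 0,\ 0,\ -\frac12$ |
| $X:2\to3$ | $3$ | $(y,z)=(0,1)$ | $0,\ 1,\ 2,\ 2$ |
| $X:1\to3$ | $3$ | $(y,z)=(1,0)$ | $0,\ 1,\ 0,\ 1$ |
| $Y$ | $1$ | $x=0,3$ with probabilities $\frac12,\frac12$ | $0,\ 0$ |
| $Z$ | $1$ | $x=1,2,3$ with probabilities $\frac14,\frac14,\frac12$ | $0,\ 0$ |

Each target is a best response in $g$. So in $g^\theta$, for $\theta>0$, each target is strictly better than every lower action.

Fix a small $\theta>0$. In every supermodular game $g'$ sufficiently close to $g^\theta$, these strict comparisons persist, $\mathbf 0$ is strictly robust, and $(3,1,1)$ is a strict equilibrium. These games contain a nonempty open set, because adding a small positive multiple of $a_i\sum_{j\ne i}a_j$ to each payoff makes all the supermodularity inequalities strict.

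**Claim A.5.** *Let $L_i$ be finite sets of labels, let $h_i\colon L_i\to A_i$ be maps that attain $m_i$, and let $F\colon\prod_iL_i\to\mathbb R$. Suppose that for every $i$ and every belief $Q$ on $L_{-i}$, some maximizer $\ell_i$ of $F(\cdot,Q)$ has $h_i(\ell_i)$ at least as large as the smallest best response in $g'$ to the belief $h_{-i}(Q)$. Then $F$ has a global maximizer $\ell$ with $h(\ell)=(3,1,1)$.*

*Proof.* Let $\ell^*$ be a global maximizer of $F$. We define an auxiliary finite game among the six agents. Each agent chooses a label of its player whose image under $h$ is at least the agent's target. An ascent is then drawn from (3). The players start with the labels $\ell^*$, and at each move the mover's label is replaced by the label chosen by the corresponding agent. An agent's payoff is the expected value of $F$ immediately after its move, conditional on its moving.

Take a mixed Nash equilibrium of this game. Fix an agent, and let $Q$ be its belief about the other players' labels at the time of its move. The images of those labels are at least the actions that the opponents have reached in (3). By supermodularity, the agent's target is strictly better than every lower action against $h_{-i}(Q)$.

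By hypothesis, some maximizer of $F(\cdot,Q)$ over all of $L_i$ is therefore available to the agent. So every label that it uses maximizes $F(\cdot,Q)$ over all of $L_i$.

The label that the agent replaces is either $\ell_i^*$ or the label chosen by one fixed earlier agent of the same player. In both cases it is independent of the ascent and of the other players' labels. So the expected change in $F$ at the agent's move is nonnegative.

Summing over the six agents, the expected final value of $F$ is at least $F(\ell^*)$. The final label profile is thus almost surely a global maximizer. Its image under $h$ is $(3,1,1)$. ∎

If $\mathbf 0$ were a monotone potential maximizer of $g'$, its potential would satisfy the hypothesis of Claim A.5, with $L_i=A_i$ and $h_i$ the identity. This is impossible, since that potential is uniquely maximized at $\mathbf 0$.

A generalized potential satisfies the hypothesis with $L_i=\mathcal A_i$ and with $h_i$ assigning to each set its largest element. Indeed, $h_{-i}(Q)$ is obtained by selecting actions from the opponents' sets, so an inclusion-maximal maximizer contains a best response to it. Every generalized potential maximizer therefore contains $(3,1,1)$. ∎

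## References

Basteck, C., T. R. Daniëls and F. Heinemann (2013). Characterising equilibrium selection in global games with strategic complementarities. *Journal of Economic Theory* 148.

Carlsson, H. and E. van Damme (1993). Global games and equilibrium selection. *Econometrica* 61.

Frankel, D. M., S. Morris and A. Pauzner (2003). Equilibrium selection in global games with strategic complementarities. *Journal of Economic Theory* 108.

Gossner, O. and R. Veiel. Information design for rationalizability. Working paper.

Jakobsen, S. K., T. B. Sørensen and V. Conitzer (2016). Timeability of extensive-form games. *Innovations in Theoretical Computer Science*.

Kajii, A. and S. Morris (1997). The robustness of equilibria to incomplete information. *Econometrica* 65.

Monderer, D. and D. Samet (1989). Approximating common knowledge with common beliefs. *Games and Economic Behavior* 1.

Morris, S., D. Oyama and S. Takahashi (2023). Strict robustness to incomplete information. *Japanese Economic Review* 74.

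Morris, S., D. Oyama and S. Takahashi (2024). Implementation via information design in binary-action supermodular games. *Econometrica* 92.

Morris, S. and T. Ui (2005). Generalized potentials and robust sets of equilibria. *Journal of Economic Theory* 124.

Oyama, D. and S. Takahashi (2011). On the relationship between robustness to incomplete information and noise-independent selection in global games. *Journal of Mathematical Economics* 47.

Oyama, D. and S. Takahashi (2020). Generalized belief operator and robustness in binary-action supermodular games. *Econometrica* 88.

Oyama, D., S. Takahashi and J. Hofbauer (2008). Monotone methods for equilibrium selection under perfect foresight dynamics. *Theoretical Economics* 3.

Rospuskova, O., O. Tamuz and J. Zhang (2026). Local global games and network common learning. arXiv:2607.28821.

Rubinstein, A. (1989). The electronic mail game: strategic behavior under "almost common knowledge." *American Economic Review* 79.

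Ui, T. (2001). Robust equilibria of potential games. *Econometrica* 69.
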